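# Level lines of $|\nabla\phi|^p$ surfaces above a wall: the Solid-On-Solid limit law, and all diverging levels for $p>1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Lubetzky proved that, for $p>1$, any fixed number of top level lines of the low-temperature $|\nabla\phi|^p$ surface above a wall converge to independent Ferrari–Spohn diffusions. We extend this in two directions. First, we settle the remaining case $p=1$: the top level lines of the Solid-On-Solid model converge to the area-tilted Brownian line ensemble of Caputo, Ioffe and Wachtel. Second, for $p>1$ we obtain the Ferrari–Spohn limit at all levels that tend to infinity, however slowly. The main tool for $p=1$ is an exact switching identity that rules out pinning between level lines.

## 1. Setting and results

Fix $p\ge1$ and a sufficiently large $\beta$. For finite sets $F\subset V\subset\mathbb Z^2$, let $\mu^\xi_{V,F}$ be the law on functions $\phi:\mathbb Z^2\to\mathbb Z$ with $\phi=\xi$ off $V$ and $\phi\ge0$ on $F$, with weights
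$$\exp\Big(-\beta\sum_{uv}|\phi_u-\phi_v|^p\Big).$$
The sum is over edges meeting $V$. Write $\mu_V^\xi$ when $F=\emptyset$, and $\mu_\infty$ for the infinite-volume limit of $\mu^0_V$. Put
$$\Lambda_L=\{(x,y)\in\mathbb Z^2:-L/2<x\le L/2,\ 1\le y\le L\},\qquad \pi_L=\mu^0_{\Lambda_L,\Lambda_L},\qquad N_j=\frac1{\mu_\infty(\phi_o=j)}.$$
The case $p=2$ is the Discrete Gaussian model, and $p=1$ is the Solid-On-Solid (SOS) model.

The bonds dual to edges $uv$ with $\phi_u<j\le\phi_v$ split, by the usual north-east rule, into *level-$j$ contours*. Closed contours are called *loops*. Let $\mathcal L_j$ be the union of the level-$j$ loops of diameter at least $N_j^{1/6}$. For the top levels this is, with high probability (w.h.p.), the unique macroscopic level line.

Random sets *converge at scale $s$* to continuous processes if, for every $S$, their images under
$$(x,y)\mapsto(x/s^2,\,y/s),$$
intersected with $[-S,S]\times\mathbb R$, converge jointly in law, in the Hausdorff metric, to the graphs of the processes. In particular, the lowest and the highest point in each column then converge uniformly to the same limit.

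### Previous results

For $p>1$, let $H(L)=\max\{j:N_j\le L/(5\beta)\}$. Chen and Lubetzky [CL, Theorems 1.1 and 1.5] proved that, for fixed $m$, the lines $\mathcal L_H,\dots,\mathcal L_{H+1-m}$ converge, each at its scale $N_j^{1/3}$, to independent Ferrari–Spohn diffusions. Their exceptional set of side lengths was removed in [CL2].

For $p=1$, fluctuations of order $L^{1/3+o(1)}$ were proved in [CLMST], and a lower bound of order $L^{1/3}$ in [CKL]. The strongest result is due to Chen, Hegde, Kim and Serio [CHKS], who proved tightness of the heights at scale $L^{1/3}$, with upper tail bounds. The conjectured limit was constructed in [CIW] and obtained for random walk models in [Se, HKS]. Convergence for the SOS surface itself is posed as open in [CL, §1.3] and described as ongoing work in [CHKS, §1.3.2].

### New results

All Brownian bridges below have variance $\sigma^2$ per unit time, where $\sigma=\sigma(p,\beta)>0$ is defined in (4.3).

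For $p=1$ put $\lambda=e^{4\beta}$. Take $k$ bridges on $[-T,T]$ with zero endpoints, conditioned on $B_1>\dots>B_k>0$ and weighted by $\exp(-\sum_i\lambda^{i-1}\int B_i)$. As $k,T\to\infty$ they converge to the *area-tilted line ensemble* $X_1>X_2>\dots>0$ of [CIW].

**Theorem A.** *Let $p=1$, and let $\mathfrak h$ be the most frequent height of $\phi\sim\pi_L$ in $\Lambda_L$. Fix $m$. As $L\to\infty$ through odd integers, the sets*
$$\mathcal L_{\mathfrak h+1-i}\cap\{y\le L/2\},\qquad i=1,\dots,m,$$
*converge jointly at scale $N_{\mathfrak h}^{1/3}$ to $(X_1,\dots,X_m)$.*

Critical side lengths, at which $\mathfrak h$ is random, are allowed. Odd $L$ is the convention of [CHKS], and parity enters only through the bound (2.4) quoted from there.

For $p>1$, let $\mathsf{FS}_\sigma$ be the stationary Ferrari–Spohn diffusion. It is the ground-state transform of $\frac{\sigma^2}2\partial_x^2-x$ on $(0,\infty)$ with Dirichlet boundary condition.

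**Theorem B.** *Let $p>1$ and fix $m$. Let $h_1>\dots>h_m$ depend on $L$ in any way such that $h_m\to\infty$ and $L>\lceil5\beta N_{h_1}\rceil$. Then the sets $\mathcal L_{h_i}\cap\{y\le N_{h_i}^{2/3}\}$, each at scale $N_{h_i}^{1/3}$, converge jointly to $m$ independent copies of $\mathsf{FS}_\sigma$.*

The levels treated in [CL] are $h_i=H+1-i$. Theorem B shows, for example, that the Discrete Gaussian line at level $\lfloor\alpha H\rfloor$, $0<\alpha<1$, has Ferrari–Spohn fluctuations of size $L^{\alpha^2/3+o(1)}$.

### Method

We never estimate the interaction between two level lines, or between a line and the wall. Section 5 writes a system of several lines exactly as two independent smaller systems conditioned on a non-connection event, which becomes non-intersection in the limit. Section 6 then traps the true surface between two such systems, shifted slightly up and slightly down.

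The switching identity is a form of Sheffield's cluster swapping [Sh]. The comparisons use disagreement percolation [vdB]. Proving the two bounds separately follows [CL], and the comparison with a stationary ensemble between two random times is inspired by [CG]. The one-line analysis uses standard cluster expansion and renewal methods [DKS, IST, Ko].

## 2. Quoted results

Distances are in $\ell^\infty$. A *path* uses nearest-neighbour steps, and a *$*$-path* may also use diagonal steps. A *domain* is a finite set with connected complement. A loop is a *bump* if its higher side is inside, and a *pit* otherwise. Constants in counting bounds such as $C^n$ do not depend on $\beta$.

**(Q1) Monotonicity** [CL, Claim A.1]. The measure $\mu^\xi_{V,F}$ satisfies the FKG inequality and is stochastically increasing in $\xi$ and in $F$. In particular $\pi_\ell\preceq\pi_L$ for $\ell\le L$.

**(Q2) Spikes.** For large $j$, every domain $D$ and every fixed $a$,
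$$\mu^0_D(\phi_u\ge j)\le N_j^{-0.9},\tag{2.1}$$
$$\sup_{u\ne v}\mu_\infty(\phi_u\ge j,\ \phi_v\ge j)=o\big(N_j^{-1}(\log N_j)^{-a}\big).\tag{2.2}$$
Moreover,
$$N_j\sim c\lambda^j\quad(p=1),\qquad\quad e^{j^c}\le N_j/N_{j-1}\le N_j^{o(1)}\quad(p>1).\tag{2.3}$$

For $p>1$, see [CL, Theorems 2.5 and 7.1, Lemmas 2.8 and 7.10], which build on [LMS]. Here (2.2) follows from (2.3) and their bounds $\mu_\infty(\phi_v=j\mid\phi_u=j)\le e^{-j^c}$ and $\log N_j=O(j^2)$.

For $p=1$, (2.3) follows from [CLMST, Lemma 2.4]. Lowering by one the interiors of the outermost level-$j$ loops around the given sites, and iterating in $j$, bounds the left sides of (2.1) and (2.2) by $(Ce^{-4\beta})^j$ and $(Ce^{-6\beta})^j$ respectively. This suffices.

**(Q3) The SOS surface.** Let $p=1$. The following hold w.h.p. by [CLMST, Theorems 1 and 2] and, for critical $L$, [CL2, Theorem 1.4]; see the summary in [CHKS, §1.1].

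- We have $\lfloor\frac1{4\beta}\log L\rfloor-\mathfrak h\in\{0,1\}$, and at least $9/10$ of the sites have height $\mathfrak h$.
- No level above $\mathfrak h$ has a loop longer than $\log^2L$.
- For fixed $i\ge1$, level $\mathfrak h+1-i$ has exactly one such loop. It is a bump surrounding the central square of side $L/4$.

Let $M_i(J)$ be the largest $y\le L/2$ reached by this loop over an interval $J$. By [CHKS, Theorem 2] there are $c,C$, depending only on $\beta$, such that
$$\pi_L\big(M_i(J)>R\lambda^{-i/3}L^{1/3}\big)\le Ce^{-cR^{3/2}}\tag{2.4}$$
for fixed $i$ and $R\ge C$, all large odd $L$, and all $J\subset[-L/10,L/10]$ of length at most $c\lambda^{-2i/3}L^{2/3}$.

**(Q4) The case $p>1$** [CL, Theorems 1.1, 1.5 and 4.4, Remark 1.4, §7]. Let $h\to\infty$ and $\ell=\lceil5\beta N_h\rceil+1$. This is a non-exceptional side length with $H(\ell)=h$. Under $\pi_\ell$, for $j=h$ and $j=h-1$, w.h.p. the macroscopic level-$j$ bump surrounds all sites with $|x|\le\ell/10$ and $N_j^{1/3}(\log\ell)^{16}\le y\le\ell/2$. The highest point of $\mathcal L_h$ below $\ell/2$, as a function of $x$ and at scale $N_h^{1/3}$, converges locally uniformly to a stationary continuous process.

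**(Q5) The limits.** For $p>1$ write $X_1=\mathsf{FS}_\sigma$ and $X_2\equiv0$, and always take $k=1$ below. For every $p\geq 1$:

1. $X$ is stationary and mixing.
2. Given $X_{k+1}$, and given $X$ outside an interval, $(X_1,\dots,X_k)$ on that interval has the law of independent bridges reweighted by $\mathbf 1\{B_1>\dots>B_k>X_{k+1}\}\exp(-\sum_i\lambda^{i-1}\int B_i)$.
3. For $p=1$, $\sup_{[-T,T]}X_k\to0$ in probability as $k\to\infty$.

For $p=1$ see [CIW] and [CG]; mixing is proved in [CG]. For $p>1$, item 1 is classical and item 2 is the Feynman–Kac formula. By items 2 and 3, the events $\{X_1(0)<\varepsilon\}$ and $\{X_k(0)>K\}$ have positive probability for all $\varepsilon,K>0$.

## 3. Defects and comparison

A random family of loops is *$A$-sparse* if, for any loops $\gamma_1,\dots,\gamma_q$ whose interiors are at mutual distance at least 2,
$$\mathbb P(\text{all the }\gamma_i\text{ belong to the family})\le A\exp\Big(-\frac\beta4\sum_i|\gamma_i|\Big).$$
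For all boundary conditions used here, loops enclose only sites of $V$. Raising the interiors of given pits by one is injective, respects the floor, and lowers the energy by at least $\beta\sum|\gamma_i|$. So pits are 1-sparse under $\mu^\xi_{V,F}$. Likewise, bumps are 1-sparse when $F=\emptyset$. Conditioning on an event $\mathcal E$ multiplies $A$ by at most $1/\mathbb P(\mathcal E)$.

**Lemma 3.1.** *Let $\mathcal Z$ be the union of the interiors of the loops in at most five $A$-sparse families, not necessarily independent. For $r\ge1$, a given site lies in a $*$-component of $\mathcal Z$ of diameter at least $r$ with probability at most $Ae^{-r}$.*

*Proof.* Take a shortest sequence of these loops such that the first surrounds the site, consecutive interiors are within distance 1, and the last interior reaches distance $r/2$ from the site. Non-consecutive interiors are then at distance at least 2, and the total length $n$ is at least $r$.

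There are at most $C^n$ such sequences, with each loop labelled by its family. Sort the loops by family and by parity of index. One of the ten classes has total length at least $n/10$. So the probability is at most $A\sum_{n\ge r}C^ne^{-\beta n/40}$. ∎

When working at scale $s\to\infty$, put $r=\lceil\log^2s\rceil$, and call a set *thin* if all its $*$-components have diameter less than $r$. If $A\le s$, then $\mathcal Z$ is w.h.p. thin in any given box of size polynomial in $s$. Planar duality gives:

**(D)** Fix a continuous function $f$ on a compact interval and $\varepsilon>0$. If $s$ is large and $\mathcal Z$ is thin, there is a left-to-right path avoiding $\mathcal Z$ whose rescaled height stays within $\varepsilon$ of $f$.

Indeed, otherwise a $*$-path in $\mathcal Z$ would cross this tube from bottom to top.

A field $\phi$ is *Gibbs in $R$* if its conditional law, given its values off $R$, is $\mu^\phi_{R,R}$.

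**Lemma 3.2.** *Let $\phi,\psi$ be independent and Gibbs in $R$. Let $\mathcal C$ be the set of sites joined to $R^c$ by a path on which $\psi>\phi$, endpoints included. On an extended probability space there are $\tilde\phi\overset d=\phi$ and $\tilde\psi\overset d=\psi$ with $\tilde\psi\le\tilde\phi$ on $R\setminus\mathcal C$.*

*Proof.* Let $D$ be the set of sites of $R$ that are neither in $\mathcal C$ nor adjacent to it. Changing the fields on $D$ does not change $\mathcal C$. So, given $D$ and the fields off $D$, both fields have their Gibbs laws in $D$. At each site outside $D\cup\mathcal C$ we have $\psi\le\phi$, and this includes the outer boundary of $D$. Resample both fields in $D$ using the monotone coupling from (Q1). ∎

The same proof works without floors, with $\ne$ in place of $>$ and the identity coupling. Under zero boundary conditions, every site of nonzero height lies inside a loop. Hence, by Lemma 3.1, if $D'\subset D$ are domains and $\operatorname{dist}(U,(D')^c)>r$,
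$$\big\|\mu^0_D(\phi|_U\in\cdot)-\mu^0_{D'}(\phi|_U\in\cdot)\big\|_{\rm TV}\le|U|e^{-r}.\tag{3.1}$$
This holds for any $r\geq 1$, and also with $\mu_\infty$ in place of $\mu_D^0$. By (2.3), $\mu_\infty(\phi_o\ge j)\le2/N_j$ for large $j$. Therefore
$$\mu^0_D(\phi_u\ge j)\le3/N_j\qquad\text{if }\operatorname{dist}(u,D^c)\ge2\log^2N_j.\tag{3.2}$$

**Lemma 3.3.** *For large $j$ and every $L$, the level-$j$ bumps of diameter at most $N_j$ are 1-sparse under $\pi_L$.*

*Proof.* Fix loops $\gamma_i$ as in the definition. Let $D$ consist of the interior sites at distance at least 2 from the exterior. The event that all the $\gamma_i$ are level-$j$ bumps is determined off $D$, as is the event that $\phi\ge j$ on their inner sides.

Now enlarge $D$ to $D'$, the set of all interior sites whose height is not constrained by this event. Given the event and the field off $D'$, the boundary values of $D'$ are at least $j$. Constraints of the form $\phi_u\ge j$ only raise the field. So we may also release those at sites with no exterior nearest neighbour, after which $D'$ is a domain and the field in it dominates $\mu^j_{D'}$.

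Each $\gamma_i$ encloses at most $|\gamma_i|N_j$ sites. By (2.1) and (3.2),
$$\sum_{u\in D'}\mu_{D'}^j(\phi_u\le0)\le4\sum_i|\gamma_i|.$$
By FKG, $\phi\ge1$ inside all the loops with conditional probability at least $e^{-8\sum|\gamma_i|}$. On that event the interiors may be lowered by one. So the original event has probability at most $e^{-(\beta-8)\sum|\gamma_i|}$. ∎

## 4. One line

Fix $t_-<t_+$, $K>0$, $a_1>\dots>a_k$ and $b_1>\dots>b_k$. For $s\to\infty$ let
$$V=\{t_-s^2\le x\le t_+s^2,\ |y|\le s^3\},\qquad F=V\cap\{|y|\le Ks\}.$$
The *staircase* boundary condition with top height $h$ is $\xi(x,y)=h-\#\{i:y\le a_is\}$ to the left of the middle of $V$, and the same with $b_i$ to the right.

For $i\le k$ there is one infinite contour at level $h+1-i$. Call its part across $V$ *line $i$*. All other contours are loops. If $\mathcal Z(\phi)$ is the union of their interiors, then
$$\phi_u=h-\#\{i:u\text{ is below line }i\}\qquad\text{for }u\notin\mathcal Z(\phi).\tag{4.1}$$

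**Proposition 4.1.** *Let $k=1$ and $\phi\sim\mu_V^\xi$. The line converges at scale $s$ to a Brownian bridge from $(t_-,a_1)$ to $(t_+,b_1)$.*

*Proof.* **Polymers.** Let $V^*$ be the dual rectangle formed by the corners of the unit cells of $V$, and let $n\asymp s^2$ be its number of columns. Rotating the gradient identifies height functions with integer flows $f$ on $V^*$ that have a unit source and a unit sink at the two jumps of $\xi$.

A *polymer* is a connected component of the support of $f$, together with its flow. Its weight is $w=e^{-\beta\sum|f_e|^p}$ and its size is $\|\cdot\|=\sum|f_e|$. One polymer $\Gamma$ joins the source to the sink and contains the line. The others are divergence-free. The only constraint between polymers is vertex-disjointness.

At most $C^q$ polymers of size $q$ pass through a given vertex. So the Kotecký–Preiss theorem [KP] applies. It writes the log partition function of the divergence-free polymers in a vertex set $W$ as $\sum_{C\subset W}\Phi(C)$. The function $\Phi$ is supported on connected sets, is invariant under lattice symmetries, and satisfies $|\Phi(C)|\le e^{-\beta|C|/2}$. Thus
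$$\mu_V^\xi(\Gamma)\propto w(\Gamma)\exp\Big(-\sum_{C\subset V^*,\ C\cap\Gamma\ne\emptyset}\Phi(C)\Big).\tag{4.2}$$
Comparison with a shortest path shows that $\|\Gamma\|\le2n$ except with probability $e^{-n}$. The same is true if $V^*$ is replaced in (4.2) by the infinite vertical strip $\Sigma$. Since $s^3\gg n$, this replacement changes the law by $o(1)$ in total variation. We work in $\Sigma$.

**Renewal structure.** For a finite connected vertex set $C$ meeting $\Gamma$, put
$$\Psi(C,\Gamma)=\exp\big(|C\cap\Gamma|e^{-\beta|C|/2}-\Phi(C)\mathbf 1_{C\subset\Sigma}\big)-1\in[0,e^{-\beta|C|/3}].$$
Let $c_\beta=\sum_{C\ni0}e^{-\beta|C|/2}$, and let $v(\Gamma)$ be the number of vertices of $\Gamma$. The weight (4.2) equals
$$\sum_{\mathcal S}w(\Gamma)e^{-c_\beta v(\Gamma)}\prod_{C\in\mathcal S}\Psi(C,\Gamma),$$
where $\mathcal S$ runs over finite collections of connected sets meeting $\Gamma$. This defines a law on pairs $(\Gamma,\mathcal S)$.

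Call the gap between two adjacent columns a *cut* if exactly one bond of $\Gamma$, and no member of $\mathcal S$, crosses it. That bond carries unit flow. Deleting these bonds splits the pair into *pieces*, and the weight factorises over the pieces.

Suppose a piece occupies $\ell$ columns and has vertical displacement $d$. Normalise its weight by the factor $e^{\beta(\ell-1)+c_\beta\ell}$, and call the result $q$. Up to a factor depending only on $n$, the weight of a pair is the product of the $q$'s. Define the *excess* of a piece as
$$\nu=(\text{size of its flow})-(\ell-1)+\sum|C|,$$
the sum being over its sets $C$.

None of the $\ell-1$ inner gaps is a cut, so $\nu\ge\ell-1$. Hence the piece has total size at most $2\nu$, there are at most $C^\nu$ pieces with excess $\nu$, and each has $q\le e^{-\beta\nu/3}$. The only piece with $\nu=0$ is a single vertex, and it has $q=1$.

So there is $z\in(1/2,1)$ for which $qz^\ell$ is a probability law on the pieces lying between two cuts, and the size has exponential tails. The first and last pieces have their own weights, which obey the same bounds. Pairs with no cut have exponentially small total weight.

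The step $(\ell,d)$ is symmetric in $d$ and gives positive mass to $(1,0)$, $(1,1)$ and $(2,0)$. Put
$$\sigma^2=\mathbb E d^2/\mathbb E\ell.\tag{4.3}$$

**The bridge.** Let $G(n,y)$ be the probability that the walk with these steps visits $(n,y)$. Sum the lattice local central limit theorem over the numbers of steps within $\sqrt n\log n$ of $n/\mathbb E\ell$. The other terms are negligible, so, uniformly in $y$,
$$G(n,y)=\frac{e^{-y^2/(2\sigma^2n)}}{\mathbb E\ell\,\sqrt{2\pi\sigma^2n}}+o(n^{-1/2}).$$
Fixing the endpoints therefore costs only a polynomial factor, and w.h.p. every piece has size less than $r$.

Given the two end pieces, the rest is the walk conditioned to visit a point $(n',y)$ with $n'\sim n$ and $y=(b_1-a_1)s+o(s)$. Stop it when it first passes column $\theta n$, where $\theta<1$, say at $(n_1,y_1)$. Its density relative to the free walk is $G(n'-n_1,y-y_1)/G(n',y)$. This converges to the density of the Brownian bridge relative to Brownian motion. Donsker's theorem gives convergence on this initial segment. The same argument from the other end gives tightness on the whole interval. ∎

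The proof shows that all of $\Gamma$ converges to the bridge, and that w.h.p. every cycle of $\Gamma$ has diameter less than $r$.

Write $[x]_K=\max(-K,\min(x,K))$. Given $\kappa>0$, let $\mathbb P^K$ be the law of $k$ independent bridges from $(t_-,a_i)$ to $(t_+,b_i)$, reweighted by
$$\mathbf 1\{B_1>\dots>B_k\}\exp\Big(-\kappa\sum_{i=1}^k\lambda^{i-1}\int_{t_-}^{t_+}[B_i(t)]_K\,dt\Big).$$

**Proposition 4.2.** *Suppose $s^3/N_h\to\kappa\in(0,\infty)$, and either $k=1$ or $p=1$. Under $\mu^\xi_{V,F}$, the pits and the bumps are $O(1)$-sparse, and the $k$ lines converge at scale $s$ to $\mathbb P^K$.*

*Proof of sparsity.* By (Q1), (2.1) and (3.2),
$$\mu_V^\xi(\phi\ge0\text{ on }F)\ge\prod_{u\in F}\big(1-\mu_V^0(\phi_u\ge h+1-k)\big)\ge c>0.\tag{4.4}$$
So the floor multiplies the sparsity constant by at most $1/c$.

*Proof of convergence for $k=1$.* We work under $\mu_V^\xi$ and compute the probability of the floor event given $\Gamma$. Let $F'$ be the set of sites of $F$ at distance more than $2r$ from $\Gamma\cup V^c$.

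**Sites of $F\setminus F'$.** We claim that w.h.p. $\phi\ge0$ at all of them. There are $O(rs)$ sites of $F$ within $2r$ of $V^c$. Each is negative with probability at most $N_h^{-0.9}$, so these sites are negligible.

For $u\in F$, let $E_u$ be the event that bonds of nonzero gradient connect distance $3r$ from $u$ to distance $5r$. It holds whenever $u$ is within $2r$ of $\Gamma$. The bound on $\|\Gamma\|$ and the Peierls bound for the other polymers give $\sum_u\mathbb P(E_u)=O(nr^2)$.

Sites with $\phi<h-1$ lie in pits. So w.h.p. every $u\in F$ is surrounded, within distance $2r$, by a circuit on which $\phi\ge h-1$. Condition on the outermost such circuit and on the field on and outside it. This determines $E_u$. By (Q1) and (2.1), the conditional probability of $\phi_u<0$ is at most $N_h^{-0.9}$. Since $nr^2N_h^{-0.9}\to0$, the claim follows.

**Sites of $F'$.** Given $\Gamma$, we have $\phi=g+\eta$. Here $g$ is the height function whose flow is $\Gamma$, and $\eta\sim\mu_D^0$, where the domain $D$ consists of the sites of $V$ with no corner in $\Gamma$. When the cycles of $\Gamma$ are small, $g$ on $F'$ equals $h$ above $\Gamma$ and $h-1$ below it.

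Let $Z=\#\{u\in F':\eta_u<-g_u\}$, and put
$$\theta=\sum_{u\in F'}\mu_\infty(\phi_o<-g_u)=|F|\,\mu_\infty(\phi_o>h)+\frac{\#\{u\in F'\text{ below }\Gamma\}}{N_h}+o(1).$$
This quantity is bounded. We show that the $q$-th factorial moment of $Z$ is $\theta^q+o(1)$, uniformly over such $\Gamma$ with $\|\Gamma\|\le2n$.

By (3.1), the tuples whose mutual distances all exceed $3r$ contribute $\theta^q+o(1)$. Split any other tuple into groups by linking sites within distance $3r$. In each group of size at least two, keep only two sites. By (3.1) the groups decouple up to an error $O(e^{-r})$, which is negligible even after summing over all tuples. After summation, each singleton contributes $O(1)$. By (2.2), each larger group contributes $O(|F|r^{2q})\cdot o(N_h^{-1}r^{-2q})=o(1)$. This proves the moment estimate.

It follows that $\mathbb P(Z=0\mid\Gamma)=e^{-\theta}+o(1)$. The first term of $\theta$ does not depend on $\Gamma$. The second converges, jointly with $\Gamma$, to $\kappa\int([B]_K+K)$. Conditioning on the floor therefore gives the limit $\mathbb P^K$. ∎

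## 5. Several lines: the switching identity

In this section $p=1$. Fix an integer $c$, and put
$$\mathsf A=\{u\notin V:\xi_u>c\},\qquad \mathsf B=\{u\notin V:\xi_u<c\}.$$
Take independent fields $\psi^+\sim\mu^{\xi\vee c}_{V,F}$ and $\psi^-\sim\mu^{\xi\wedge c}_{V,F}$. Let $I_u$ be the real interval with endpoints $\psi^\pm_u$. For an edge $e=uv$ meeting $V$, let $o_e$ be the length of $I_u\cap I_v$.

Let $U_e$ be independent uniform variables on $[0,1]$. Declare $e$ *open* if $\psi^+-\psi^-$ has the same sign at $u$ and $v$, and $U_e>e^{-2\beta o_e}$. Define
$$\phi=\psi^-\text{ on the open cluster of }\mathsf B,\qquad\phi=\psi^+\text{ elsewhere.}$$

**Lemma 5.1 (switching).** *Conditionally on the event $\{\mathsf A\not\leftrightarrow \mathsf B\}$ that no open path joins $\mathsf A$ to $\mathsf B$, the field $\phi$ has law $\mu^\xi_{V,F}$.*

*Proof.* For any pair of fields, let $M$ and $m$ be their pointwise maximum and minimum, and put $a_e=|M_u-M_v|+|m_u-m_v|$. We have
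$$|M_u-m_v|+|m_u-M_v|=a_e+2o_e.$$
So the joint weight of the pair and the edge states is a product of the factors
$$e^{-\beta a_e}e^{-2\beta o_e}\quad(e\text{ closed}),\qquad e^{-\beta a_e}(1-e^{-2\beta o_e})\mathbf 1\{\text{signs agree}\}\quad(e\text{ open}).$$
Exchanging the two fields on a union of open clusters preserves this weight and the floor.

For a pair with boundary conditions $(\xi,c)$, the signs on $\mathsf A$ and $\mathsf B$ are opposite, so $\mathsf A\not\leftrightarrow \mathsf B$ holds automatically. The remaining sites outside $V$ have no open edges. Exchanging the fields on the cluster of $\mathsf B$ is therefore a weight-preserving bijection between:

- configurations with boundary conditions $(\xi,c)$; and
- configurations with boundary conditions $(\xi\vee c,\xi\wedge c)$ in which $\mathsf A\not\leftrightarrow \mathsf B$.

In the first ensemble, the first field has law $\mu^\xi_{V,F}$. ∎

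We need one fact about bridges. If $f$ is continuous and the endpoints of a bridge $B$ lie strictly above $f$, then
$$\mathbb P(\min(B-f)=0)=0,\qquad\mathbb P(\min(B-f)>0)>0.\tag{5.1}$$
For the first statement, write $B=B'+\zeta\chi$, where $\chi$ is the first sine mode and $\zeta$ is a Gaussian independent of $B'$. Since $\chi>0$ in the interior, at most one value of $\zeta$ gives minimum zero. The second statement holds because the bridge has full support.

*Proof of Proposition 4.2 for $k\ge2$.* We use induction on $k$, with $c=h-1$. The field $\psi^+$ has one line. The field $\psi^-$ has $k-1$ lines and top height $h-1$, and $s^3/N_{h-1}\to\kappa\lambda$.

By induction and Skorokhod representation, we may assume that their lines converge almost surely to $B_1$ and to $B_2>\dots>B_k$. These two limits are independent and carry the required area tilts. By (5.1) and absolute continuity, $\min(B_1-B_2)$ is almost surely nonzero, and it is positive with positive probability.

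Let $\mathcal Z$ be the union of $\mathcal Z(\psi^+)$, $\mathcal Z(\psi^-)$, and the endpoints of the edges with $U_e\le e^{-2\beta}$. The loops of length six around these edges form a 1-sparse family. By Lemma 3.1, $\mathcal Z$ is thin w.h.p. Off $\mathcal Z$, both fields obey (4.1), and every edge with agreeing signs and $o_e\ge1$ is open.

All paths below are given by (D). They avoid $\mathcal Z$ and cross $V$, starting and ending just outside it.

**Case 1: $\min(B_1-B_2)<0$.** For small $\varepsilon$, take a path close to $B_1+\varepsilon$ and a path close to $B_2-\varepsilon$.

On the first, $\psi^+=c+1$ and $\psi^-\le c$. So it is open, and it starts in $\mathsf A$. On the second, $\psi^-\le c-1$ and $\psi^+\ge c$. So it is open, and it starts in $\mathsf B$.

The first path starts above the second and is below it at some later column. By planarity they share a site. Hence $\mathsf A\leftrightarrow \mathsf B$.

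**Case 2: $\min(B_1-B_2)>0$.** On a path close to $(B_1+B_2)/2$ we have $\psi^+=\psi^-=c$. No open edge touches this path, so $\mathsf A\not\leftrightarrow \mathsf B$.

Next take paths close to $B_i\pm\varepsilon$, with $\varepsilon$ much smaller than all the gaps between the curves. On each path both $\psi^+$ and $\psi^-$ are constant. Either the two constants are equal, or the whole path is open and lies in a single cluster. In both cases $\phi$ is constant on the path, so no contour of $\phi$ crosses it. Line $i$ of $\phi$ is thus trapped between the two paths around $B_i$, and it converges to $B_i$.

So the indicator of $\{\mathsf A\not\leftrightarrow \mathsf B\}$ converges in probability to that of $\{B_1>B_2\}$, and on this event the lines of $\phi$ converge to $(B_1,\dots,B_k)$. Lemma 5.1 completes the induction. ∎

## 6. A criterion for convergence near the wall

Consider a sequence of finitely supported fields $\phi\ge0$, indexed by $L$ and vanishing on $\{y\le0\}$. Let $h\to\infty$, $s=N_h^{1/3}$, and
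$$W_K=\{|x|\le Ks^2,\ 1\le y\le Ks\}.$$
Let $\mathcal Y$ be the union of the interiors of two $O(1)$-sparse families defined on the same probability space. For an interval $J$ put
$$\rho_i(J)=\max\{y/s:\ x/s^2\in J,\ 0\le y\le2s^2,\ (x,y)\notin\mathcal Y,\ \phi_{(x,y)}\le h-i\}.$$
Write $J_t=[t-1,t+1]$. We assume the following.

- **(H0)** For each $K$ and all large $L$, $\phi$ is Gibbs in $W_K$.
- **(H1)** For each $K$, w.h.p. $\phi\le h$ on $W_K\setminus\mathcal Y$.
- **(H2)** $\sup_t\limsup_L\mathbb P(\rho_1(J_t)>K)\to0$ as $K\to\infty$.
- **(H3)** For each $\varepsilon>0$, the quantity $\sup_t\limsup_L\mathbb P(\rho_{k+1}(J_t)>\varepsilon)$ tends to 0 as $k\to\infty$ if $p=1$, and equals 0 for $k=1$ if $p>1$.

Sparsity and (H1)–(H3) are preserved under conditioning on events whose probability is bounded below.

**Proposition 6.1.** *Under (H0)–(H3), the sets $\mathcal L_{h+1-i}\cap\{y\le s^2\}$, $i\le m$, converge at scale $s$ to $(X_i)_{i\le m}$. Here $m$ is any fixed integer if $p=1$, and $m=1$ if $p>1$.*

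*Proof.* Heights and curves are in rescaled coordinates. Fix an integer $S$ and a small $\varepsilon>0$. If $p>1$, take $k=k_0=1$ throughout.

Within the window $\{|x|\le Ss^2,\ 1\le y\le2s^2\}$, say that *level $j$ is below $f$* if the sites above $f$ with $\phi<j$ form a thin set. Say that *level $j$ is above $f$* if the sites below $f$ with $\phi\ge j$ form a thin set.

**Step 1: reference fields.** Suppose we are given integers $T>S$ and $k$, a shift $\delta=\pm2\varepsilon$, and a condition on the vector $X(t)$. Let $\tau_-$ be the first integer in $[-T,-S-1]$, and $\tau_+$ the last integer in $[S+1,T]$, at which the condition holds.

When both exist, condition on them, on $X$ outside $(\tau_-,\tau_+)$, and on $X_{k+1}$. The event $\{\tau_\pm=t_\pm\}$ is determined by $X$ outside $(t_-,t_+)$. So by (Q5), $(X_i+\delta)_{i\le k}$ has conditional law $\mathbb P^\infty(\,\cdot\mid B_k>g)$ with data
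$$\kappa=1,\quad t_\pm=\tau_\pm,\quad a_i=X_i(\tau_-)+\delta,\quad b_i=X_i(\tau_+)+\delta,\quad g=X_{k+1}+\delta.$$
By dominated convergence, $\mathbb P^K(\,\cdot\mid B_k>g)$ tends to this law in total variation as $K\to\infty$.

For these data, sample $\psi$, independently of $\phi$, from $\mu^\xi_{V,F}$ conditioned on the following event: the sites of $V$ on or below $g$ with $\psi>h-k$ form a thin set.

By (4.1), this event holds w.h.p. if line $k$ stays a macroscopic distance above $g$. It fails if line $k$ goes a macroscopic distance below $g$, because the higher side of that line is a $*$-path. By Proposition 4.2 and (5.1), the lines of $\psi$ converge to $\mathbb P^K(\,\cdot\mid B_k>g)$, and its loops remain $O(1)$-sparse. Also, $\psi$ is Gibbs in the part of $F$ strictly above $g$.

Thus, for large $K$ and then large $L$, any copy of $\psi$ can be coupled with $X$ so that its lines are within $\varepsilon/2$ of the curves $X_i+\delta$, except with probability $O(\varepsilon)$. Here and below we argue for fixed data and then average over the data.

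**Step 2: upper bound.** We choose the constants in the following order.

1. By (H2) and (H3), choose $K_0$ and $k_0\ge m$ so that, for each $t$, we have $\rho_1(J_t)\le K_0$ and $\rho_{k_0+1}(J_t)\le\varepsilon$, except with limiting probability at most $\varepsilon$.
2. Use the condition $X_{k_0}(t)>K_0$. By mixing, choose $T$ so that $\tau_\pm$ exist with probability at least $1-\varepsilon$.
3. By (H3), choose $k\ge k_0$ so that $\rho_{k+1}([-T-1,T+1])\le\varepsilon$, except with limiting probability at most $\varepsilon$.
4. Choose $K$ large enough for Step 1, and so that $\rho_1([-T-1,T+1])$ and $\sup_{[-T,T]}X_1$ are less than $K-3$, except with limiting probability at most $\varepsilon$.

Take $\delta=2\varepsilon$, so that $g\ge2\varepsilon$. Let $R$ be the part of $F$ strictly above $g$. Except with probability $O(\varepsilon)+o(1)$, every site outside $\mathcal Y\cup\mathcal Z(\psi)$ within distance $2r$ of the boundary of $R$ satisfies $\psi\le\phi$:

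- Near the bottom, the site is below line $k$ and above height $\varepsilon$. So $\psi=h-k\le\phi$.
- Near the top, or near a side and above height $K_0$, we have $\psi\le h\le\phi$.
- Near a side and at height at most $K_0$, the site is below line $k_0$ and above height $\varepsilon$. So $\psi\le h-k_0\le\phi$.

The set $\mathcal Y\cup\mathcal Z(\psi)$ is thin near $R$ w.h.p. So the set $\mathcal C\cap R$ of Lemma 3.2 stays within distance $r$ of the boundary of $R$, and $\tilde\psi\le\tilde\phi$ on the rest of $R$.

Couple $X$ with $\tilde\psi$ as in Step 1. Apply (4.1) to $\tilde\psi$ below height $K-1$, and use the bound on $\rho_1$ above height $K-2$. We obtain a coupling of $\phi$ and $X$ in which, except with probability $O(\varepsilon)+o(1)$,
$$\text{level }h+1-i\text{ is below }X_i+3\varepsilon\quad\text{for all }i\le m.\tag{6.1}$$

**Step 3: lower bound.** Use the condition $X_1(t)<\varepsilon$, and choose $T$ so that $\tau_\pm$ exist with probability at least $1-\varepsilon$. Choose $k\ge m$ so that $\sup_{[-T,T]}X_{k+1}<\varepsilon$ with probability at least $1-\varepsilon$. Then choose $K$ large enough for Step 1, and so that $\sup_{[-T,T]}X_1<K-3$ with probability at least $1-\varepsilon$.

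Take $\delta=-2\varepsilon$. On the events just described, $a_1$, $b_1$ and $g$ are all less than $-\varepsilon$. So both fields are Gibbs in $R=F\cap\{y\ge1\}$.

On the row below $R$ we have $\phi=0\le\psi$, because that row belongs to $F$. Sites near the sides or the top of $R$ lie above line 1 of $\psi$. By (H1), such sites satisfy $\phi\le h=\psi$ unless they belong to $\mathcal Y\cup\mathcal Z(\psi)$.

Apply Lemma 3.2 with the roles of the two fields exchanged. It gives $\tilde\phi\le\tilde\psi$ on $R$, except within distance $r$ of the sides and the top. So there is a coupling in which, except with probability $O(\varepsilon)+o(1)$,
$$\text{level }h+1-i\text{ is above }X_i-3\varepsilon\quad\text{for all }i\le m.\tag{6.2}$$

**Step 4: conclusion.** Let $\varepsilon\to0$ slowly with $L$, and glue the two couplings along $\phi$. This gives copies $X^+$ and $X^-$ of $X$ that satisfy (6.1) and (6.2) respectively, w.h.p.

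Write $j=h+1-i$. Every square of side $3r$ is crossed by a $*$-path of $\{\phi\ge j\}$ or by a $*$-path of $\{\phi<j\}$. So no such square fits above $X_i^++3\varepsilon$ and below $X_i^--3\varepsilon$. Every subsequential limit of $(X^-,X^+)$ therefore has $X_i^-\le X_i^+$ on $[-S,S]$. The two laws are equal, so
$$\sup_{[-S,S]}|X_i^+-X_i^-|\to0\quad\text{in probability.}$$

A level-$j$ contour has a $*$-path of $\{\phi\ge j\}$ on one side and a $*$-path of $\{\phi<j\}$ on the other. By (6.1) and (6.2), the part of $\mathcal L_j\cap\{y\le s^2\}$ over $[-S+1,S-1]$ lies within $o(1)$ of the graph of $X_i^+$.

Conversely, (D) gives a path of $\{\phi\ge j\}$ crossing the window just above $X_i^+$. Some level-$j$ loop surrounds this path, and that loop does not surround row 0. It belongs to $\mathcal L_j$ and meets every column of the window below the path. This proves Hausdorff convergence over $[-S+1,S-1]$, and $S$ was arbitrary. ∎

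## 7. Proof of Theorem A

By (Q3), $\mathfrak h$ takes one of two values w.h.p. Passing to subsequences, it suffices to prove convergence conditionally on $\{\mathfrak h=h\}$, where $h=h(L)$ and this event has probability bounded below.

Up to probability $o(1)$, this event coincides with the event $\mathcal E$ that most sites in the upper half of $\Lambda_L$ have height $h$. We apply Proposition 6.1 to $\pi_L(\,\cdot\mid\mathcal E)$, with $s=N_h^{1/3}\asymp L^{1/3}$. Hypothesis (H0) holds because $\mathcal E$ is determined in the upper half.

Form $\mathcal Y$ from the pits and from the level-$(h+1)$ bumps of diameter at most $N_{h+1}$. Both families are $O(1)$-sparse, the second by Lemma 3.3. By (Q3), w.h.p. all level-$(h+1)$ loops are short. This gives (H1).

A site inside the macroscopic level-$(h+1-i)$ loop with $\phi\le h-i$ lies in a pit. Hence $s\rho_i(J_t)\le M_i(s^2J_t)+1$ w.h.p. Cover $s^2J_t$ by $O(\lambda^{2i/3})$ intervals and apply (2.4). Whenever $a\lambda^{i/3}$ is large enough, this gives
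$$\sup_t\limsup_L\mathbb P(\rho_i(J_t)>a)\le C\lambda^{2i/3}\exp\big(-c\,a^{3/2}\lambda^{i/2}\big).$$
Taking $i=1$ and $a\to\infty$ gives (H2). Taking $a=\varepsilon$ and $i\to\infty$ gives (H3).

Proposition 6.1 now applies. By (2.4), w.h.p. the lines do not visit heights between $s^2$ and $L/2$ over the window. This proves Theorem A. ∎

## 8. Proof of Theorem B

Let $p>1$. The main point is (H1): the unboundedly many lines above level $h$ must not press line $h$ against the wall.

**Lemma 8.1.** *Let $h\to\infty$ with $h\le H(L)$. For each $K$, w.h.p. under $\pi_L$, every site of $W_K$ with $\phi>h$ lies inside a level-$(h+1)$ bump of diameter at most $N_{h+1}$.*

*Proof.* Let $B$ be a bridge from $(-1,-1)$ to $(1,-1)$, and put
$$4c_0=\mathbb P\big(B>1\text{ on }[-\tfrac12,\tfrac12]\big).$$
Choose $K_1\ge2$ with $\mathbb P(\max B\ge K_1-1)<c_0$. Put $M=4K_1$ and
$$Q(s)=\{|x|\le s^2,\ 1\le y\le K_1s\}.$$

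Let $\mathcal A_j(s)$ be the event that $Q(s)\setminus Q(s/M)$ contains a path with $\phi<j$ from the left part of row 1 to its right part. Define
$$\mathcal S_j=\{M^{-i}N_j^{1/3}: i\in\mathbb Z,\ \log^2j\le i\le2\log^2j\},\qquad\mathcal O_j=\bigcup_{s\in\mathcal S_j}\mathcal A_j(s).$$
By (2.3), all these boxes lie in $\Lambda_L$ when $j\le H+2$.

Also by (2.3), for large $j$ the event $\mathcal O_{j+1}$ is determined outside $Q(jN_j^{1/3})$. On $\mathcal O_{j+1}$, the path together with row 0 encloses this box. So every site of the box with $\phi>j$ lies inside a level-$(j+1)$ bump of diameter at most $N_{j+1}$. It therefore suffices to show that $\pi_L(\mathcal O_{h+1})\to1$.

**Claim.** Let $j\le H+1$ be large and $s\in\mathcal S_j$. Let $\mathcal E\subset\mathcal O_{j+1}$ be determined outside $Q(s)$, with $\pi_L(\mathcal E)\ge j^{-2}$. Then $\pi_L(\mathcal A_j(s)\mid\mathcal E)\ge c_0$.

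To prove this, let $\phi\sim\pi_L(\,\cdot\mid\mathcal E)$. It is Gibbs in $Q(s)$. By Lemma 3.3, in and near $Q(s)$ it is at most $j$ outside the interiors of a $j^2$-sparse family.

Let $\psi\sim\mu^\xi_{V,F}$ be an independent one-line staircase field at scale $s$, with top height $j$, $t_\pm=\pm1$, $a_1=b_1=-1$ and $K=K_1$. Since $s^3=o(N_j)$, the product in (4.4) tends to 1. So by Proposition 4.1 the line of $\psi$ converges to $B$.

Compare the two fields in $R=Q(s)$ exactly as in Step 3 above. Up to probability $o(1)$, the comparison can fail only if the line reaches height $K_1-1$. So, except with probability $c_0+o(1)$, we have $\tilde\phi\le\tilde\psi$ at all sites of $R$ farther than $r$ from its sides and top.

With probability at least $3c_0-o(1)$, the line of $\tilde\psi$ exceeds 1 on $[-\frac12,\frac12]$ and stays below $K_1-1$. In that case (D) gives a path on which $\tilde\psi=j-1$, running about $1/2$ below the line. One of its excursions above row 0 passes over $Q(s/M)$ and stays away from the sides and top of $R$. Hence $\mathcal A_j(s)$ holds for $\tilde\phi$ with probability at least $2c_0-o(1)$. The errors tend to zero as $j\to\infty$, uniformly in $L$, $s$ and $\mathcal E$. This proves the claim.

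Apply the claim to the scales of $\mathcal S_j$ in decreasing order. Each time, let $\mathcal E$ be $\mathcal O_{j+1}$ intersected with failure at all larger scales. For large $j$ this gives
$$\pi_L(\mathcal O_{j+1}\setminus\mathcal O_j)\le\max\big(j^{-2},(1-c_0)^{|\mathcal S_j|}\big)=j^{-2}.$$

Finally, $N_{H+2}\ge L$ for large $L$. So by Lemma 3.3 all level-$(H+2)$ bumps form a sparse family. By Lemma 3.1 and duality, $\mathcal O_{H+2}$ holds w.h.p. Hence
$$\pi_L(\mathcal O_{h+1}^c)\le o(1)+\sum_{j>h}j^{-2}\to0.\qquad∎$$

**One level.** Let $h$ be one of the $h_i$, and put $\ell=\lceil5\beta N_h\rceil+1\le L$. Couple $\phi'\sim\pi_\ell$ with $\phi\sim\pi_L$ so that $\phi'\le\phi$. Form $\mathcal Y$ from the pits of $\phi'$ and the level-$(h+1)$ bumps of $\phi$ of diameter at most $N_{h+1}$.

Hypothesis (H0) is clear, and (H1) is Lemma 8.1. Inside the macroscopic level-$j$ loop of $\phi'$ and off $\mathcal Y$, we have $\phi\ge\phi'\ge j$. So (Q4) gives (H2). It also gives (H3), because $N_{h-1}^{1/3}(\log\ell)^{16}=o(N_h^{1/3})$ by (2.3).

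Proposition 6.1 gives convergence to $\mathsf{FS}_\sigma$. It gives the same limit under $\pi_L(\,\cdot\mid\mathcal E)$, provided $\pi_L(\mathcal E)$ is bounded below and, for each $K$, the event $\mathcal E$ is eventually determined outside $W_K$.

**Independence.** We use induction on $m$. Put $w=(N_{h_m}N_{h_{m-1}})^{1/3}$. By (2.3),
$$N_{h_m}^{2/3}\ll w\ll N_{h_{m-1}}^{2/3}.$$
For $i<m$, let $\mathcal L'_i$ be the union of the arcs of level-$h_i$ contours that lie in $\{|x|\ge w\}$ and have diameter at least $N_{h_i}^{1/6}$. This set is contained in $\mathcal L_{h_i}$ and agrees with it on $\{|x|\ge w+2N_{h_i}^{1/6}\}$. So the two sets have the same scaling limit.

The sets $\mathcal L_i'$ are determined by the field on $\{|x|\ge w-1\}$, which is eventually disjoint from each box $W_K$ at scale $N_{h_m}^{1/3}$. Conditionally on any event determined by them whose probability is bounded below, $\mathcal L_{h_m}$ therefore still converges to $\mathsf{FS}_\sigma$. Together with the induction hypothesis, this gives the product law. ∎
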